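\documentclass[10pt,leqno]{article}
\usepackage[cm]{fullpage}
\usepackage{amsmath,amssymb,amsthm,esint,enumitem,hyperref}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Rc}{Rc}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\db}{\bar\partial}
\newcommand{\bD}{\mathbb D}
\newcommand{\bT}{\mathbb T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fk}{\mathfrak k}
\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[proposition]{Definition}
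\setlist[enumerate]{label=(\alph*)}

\begin{document}
\title{\textbf{The global stability of non-K\"ahler Calabi-Yau metrics}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Bismut--Hermitian--Einstein metrics are the pluriclosed analogues of Calabi-Yau metrics, and they are critical points of the generalized Einstein--Hilbert functional $\lambda$. K.-H.~Lee showed that the second variation of $\lambda$ at such a metric is non-positive along deformations of the pluriclosed structure. We prove the nonlinear statement, with no smallness assumption on the metric: a compact Bismut--Hermitian--Einstein metric maximizes $\lambda$ among all pluriclosed metrics with the same torsion class in $H^3(M,\mathbb R)$, for the given complex structure and for every nearby one. We obtain a corresponding result for all compact pluriclosed steady solitons. We also show that, up to automorphisms, pluriclosed flow converges exponentially to such a soliton from every metric in its Aeppli class.
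\end{abstract}

\section{Introduction}

A compact K\"ahler manifold with $c_1=0$ has one Ricci-flat metric in each K\"ahler class \cite{Yau}, and the K\"ahler-Ricci flow finds it from any starting point \cite{Cao}. A natural setting for a non-K\"ahler version of this theory is that of \emph{pluriclosed} metrics, the Hermitian metrics with $dd^c\omega=0$. Their Bismut connection
\[
\nabla^B=\nabla^g+\tfrac12g^{-1}H,\qquad H=-d^c\omega,
\]
has closed torsion, and its Ricci form $\rho_B$ represents $2\pi c_1(M)$. A pluriclosed metric with $\rho_B=0$ is called \emph{Bismut--Hermitian--Einstein}. These metrics are stationary for the \emph{pluriclosed flow} $\partial_t\omega=-\rho_B^{1,1}$ of Streets and Tian \cite{ST1}. Compact examples which are neither K\"ahler nor Bismut-flat are constructed in \cite{ALL,PR}.

The variational side of the theory is governed by the generalized Einstein--Hilbert functional \cite{OSW}
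\[
\lambda(g)=\inf\Big\{\int_M\Big(R-\tfrac1{12}|H|^2+|df|^2\Big)e^{-f}dV_g\ \Big|\ \int_Me^{-f}dV_g=1\Big\}.
\]
As a function of pairs $(g,H)$ with fixed class $[H]\in H^3(M,\mathbb R)$, it is critical exactly when
\begin{equation}\label{sol}
\Rc-\tfrac14H^2+\nabla^gdf=0,\qquad d^*H+\iota_{\operatorname{grad}f}H=0
\end{equation}
for some $f$. A pluriclosed metric solving \eqref{sol} is a \emph{pluriclosed steady soliton}. Compact Bismut--Hermitian--Einstein metrics are solitons \cite{GJS}. With $\theta$ the Lee form, every compact soliton carries the real holomorphic vector field $V=\frac12(\theta-df)^\sharp$.

For Fano manifolds, the study of the second variation of Perelman's entropy by Tian and Zhu \cite{TZ} has a global counterpart: K\"ahler-Ricci solitons maximize the entropy in their class and attract the flow \cite{TZZZ,DS}. In the pluriclosed case, Lee \cite[Theorem 1.2]{L1} computed the second variation of $\lambda$ at a soliton along families in which the complex structure moves with the metric, and concluded that it is non-positive at a Bismut--Hermitian--Einstein metric. He deduced dynamical stability under an integrability hypothesis. In \cite{L2} he obtained local maximality and local dynamical stability for solitons with $c_1=0$ in Aeppli cohomology, when the complex structure and the Aeppli class are fixed. Global results are known on special backgrounds. Pluriclosed flow converges on Bismut-flat manifolds, by Garcia-Fernandez, Jordan and Streets \cite{GJS} and Barbaro and Pediconi \cite{BP}, and on K\"ahler Calabi-Yau manifolds, by Streets \cite{S3}.

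Our main result replaces the inequality for the second variation by an inequality for $\lambda$ itself.

\begin{theorem}\label{T1}
Let $(M,\hat J,\hat g)$ be a compact Bismut--Hermitian--Einstein manifold with torsion $\hat H$. There is a $C^\infty$-neighborhood $\mathcal U$ of $\hat J$ in the space of complex structures such that, for every $J\in\mathcal U$ and every pluriclosed metric $g$ on $(M,J)$ with $[H]=[\hat H]\in H^3(M,\mathbb R)$,
\[
\lambda(g)\le\lambda(\hat g).
\]
If equality holds, then $g$ is a pluriclosed steady soliton.
\end{theorem}

The metric $g$ need not be close to $\hat g$, need not have any symmetry, and need not lie in a prescribed Aeppli class. No integrability of infinitesimal deformations is assumed. Differentiating twice gives the sign of the second variation along every smooth curve of pluriclosed structures with fixed $[H]$.

Neither hypothesis on $g$ can be dropped, already on the Hopf surface $S^3\times S^1$. There $\lambda(\hat g)>0$, so scaling shows that $[H]$ must be fixed. Also, $S^3$ has metrics with arbitrarily large scalar curvature and volume, namely long thin capped cylinders. Hence $\lambda$ is unbounded on general pairs $(g,H)$ with $[H]=[\hat H]$.

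For a general soliton, let $\bT$ be the closure of the group generated by $\hat JV$ and the Bismut-parallel real holomorphic vector fields. It is a torus of holomorphic isometries.

\begin{theorem}\label{T2}
Let $(M,\hat J,\hat g)$ be a compact pluriclosed steady soliton, and let $J$ be a $\bT$-invariant complex structure sufficiently close to $\hat J$. Let $g$ be any pluriclosed metric on $(M,J)$ with $[H]=[\hat H]$ whose Aeppli class is $\bT$-invariant. Then $\lambda(g)\le\lambda(\hat g)$, with equality only if $g$ is a soliton. The invariance of the class is automatic if $J=\hat J$ and $[\partial\omega]=[\partial\hat\omega]\in H^{2,1}_{\db}(M)$.
\end{theorem}

Within the Aeppli class of the soliton we also obtain global dynamical stability.

\begin{theorem}\label{T3}
Let $(M,J,\hat g)$ be a compact pluriclosed steady soliton and let $\phi_t$ be the flow of $V$. For every pluriclosed metric $g$ with $[\omega]=[\hat\omega]\in H^{1,1}_A(M)$, the pluriclosed flow $g_t$ starting at $g$ exists for all $t\geq0$. Moreover, $\phi_t^*g_t$ converges exponentially in $C^\infty$ to $G^*\hat g$ for some $G\in\Aut_0(M,J)$. If $\hat g$ is Bismut--Hermitian--Einstein, then $g_t$ itself converges.
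\end{theorem}

\begin{corollary}\label{C1}
The maximizers of $\lambda$ in the Aeppli class of a compact pluriclosed steady soliton $\hat g$ are exactly the metrics in that class of the form $G^*\hat g$ with $G\in\Aut_0(M,J)$. The class contains no other solitons.
\end{corollary}

We do not know whether Theorem \ref{T1} holds for large deformations of $\hat J$, and we do not prove convergence of the flow in other Aeppli classes.

The proof of Theorems \ref{T1} and \ref{T2} has three ingredients. First, for a $\bT$-invariant metric we find a weight whose weighted scalar curvature is a constant minus a square, and we show that the constant is at most $\lambda(\hat g)$. This constant plays the role of the invariant in \cite{TZZZ}, and the comparison was suggested by $c$-extremization \cite{BB}. Second, we remove the invariance by a Harnack inequality for families of flows. It extends the scalar curvature monotonicity of Streets \cite{S2} and uses $1$-form potentials as in \cite{S1,S3}. Third, we need these flows to exist for all time. On K\"ahler backgrounds this is part of \cite{S3}. Here we use a maximum principle on holomorphic discs. Variations of discs along boundary-unitary frames appear in the work of Du, Guo and Xie \cite{DGX} on rational curves, and extremal discs for penalized functionals appear in the recent work on Kobayashi's conjecture, see \cite{Iw,LSWZ}.

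The paper is organized as follows. Section 2 collects the formulas we need and studies the symmetries of solitons. In Section 3 we prove long-time existence and the Harnack inequality. We then let the complex structure vary and prove Theorems \ref{T1} and \ref{T2}. The last subsection proves Theorem \ref{T3}.

\section{Non-K\"ahler geometry}

\subsection{Notation}
Throughout, $M$ is compact and connected of complex dimension $n$, $\omega=\ii g_{i\bar j}dz^i\wedge d\bar z^j$ and $d^c=\ii(\db-\partial)$. We use the following conventions.
\begin{itemize}
\item $\nabla$ is the Chern connection, $\Gamma^p_{ik}=g^{p\bar j}\partial_ig_{k\bar j}$, $T^p_{ik}=\Gamma^p_{ik}-\Gamma^p_{ki}$ and $\tau_k=T^i_{ik}$. Thus $\tau=-\theta^{1,0}$ and $H_{ik\bar p}=-T_{ik\bar p}$. We put $\Delta=g^{i\bar j}\nabla_i\nabla_{\bar j}$ and $\Box=\partial_t-\Delta$.
\item Complex tensors have their Hermitian norms, for example $|a|^2=g^{i\bar j}a_i\bar a_j$. Real tensors have their Riemannian norms. Contractions written without $g^{-1}$ are taken in a unitary frame. We write $\partial\db v$ for the tensor $v_{i\bar p}$.
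\item For a $(1,0)$-form $a$, we let $\nabla a=(\nabla_pa_i)$ and
\[
(Da)_{i\bar p}=\partial_{\bar p}a_i+\partial_i\bar a_p,\quad(\bar\nabla a)_{i\bar p}=\partial_{\bar p}a_i,\quad(T\bar a)_{i\bar p}=g^{k\bar l}T_{ik\bar p}\bar a_l,\quad\cD a=(\nabla a,\ \bar\nabla a+T\bar a).
\]
The metrics in the Aeppli class of $g$ are those of the form $g+Da$.
\item The \emph{dual} of a $(1,0)$-vector field $Y$ is the form $y_i=g_{i\bar j}\bar Y^j$. The field $Y$ is holomorphic if and only if $\nabla y=0$. In that case $(L_Yg)_{i\bar p}=\partial_i\bar y_p+T_{ki\bar p}Y^k$, that is,
\begin{equation}\label{Lie}
L_Yg-Dy=-(\bar\nabla y+T\bar y).
\end{equation}
\end{itemize}

\subsection{Bismut connection and pluriclosed flow}
On $(1,0)$-forms the Bismut connection is
\begin{equation}\label{Bis}
\nabla^B_ka_i=\partial_ka_i-\Gamma^p_{ik}a_p,\qquad\nabla^B_{\bar l}a_i=\partial_{\bar l}a_i-\overline{T^i_{lk}}\,a_k.
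\end{equation}
In a holomorphic chart let $\sigma=\tau+\frac12\partial\log\det g$, so that $\sigma_k=\Gamma^i_{ik}-\frac12\Gamma^i_{ki}$. By \cite{ST1,ST2}, pluriclosed flow is
\begin{equation}\label{PCF}
\partial_tg=D\sigma=-S+Q,
\end{equation}
where $S$ is the second Chern-Ricci tensor and $Q_{k\bar l}=T^p_{ik}\overline{T^p_{il}}$. The two expressions agree on pluriclosed metrics, and the second is strictly parabolic. The flow preserves $[H]$, and $[\omega_t]=[\omega_0]-2\pi tc_1$ in $H^{1,1}_A$. We define the real-linear operator
\[
(\cP a)_k=\Delta a_k-g^{i\bar j}T^p_{ik}\partial_p\bar a_j.
\]

\begin{lemma}\label{Boch}
\begin{enumerate}
\item Along pluriclosed flow, every time-dependent $(1,0)$-form satisfies
\begin{equation}\label{B}
\Box|a|^2=2\re\langle\Box a,a\rangle-|\nabla a|^2-|\bar\nabla a|^2-|T\bar a|^2=2\re\langle\partial_ta-\cP a,a\rangle-|\cD a|^2.
\end{equation}
\item The variation of $\sigma$ in the direction $Da$ is $\cP a+\ii\,\partial\im(g^{i\bar j}\partial_i\bar a_j)$. Hence the variation of $D\sigma$ is $D\cP a$, and $\partial_t\sigma=\cP\sigma$ along the flow.
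\end{enumerate}
\end{lemma}
\begin{proof}
Commuting derivatives gives $\Delta|a|^2=2\re\langle\Delta a,a\rangle+S_{k\bar l}\bar a_ka_l+|\nabla a|^2+|\bar\nabla a|^2$. By \eqref{PCF}, $\partial_t|a|^2=2\re\langle\partial_ta,a\rangle+S_{k\bar l}\bar a_ka_l-|T\bar a|^2$. Subtracting and completing the square proves (a).

In a direction $\chi$, the variation of $\Gamma^p_{ik}$ is $g^{p\bar j}\nabla_i\chi_{k\bar j}$. So that of $\sigma_k$ is $g^{i\bar j}\nabla_i\chi_{k\bar j}-\frac12\partial_k\tr_g\chi$. Take $\chi=Da$ and use $\nabla_i\nabla_k\bar a_j=\nabla_k\nabla_i\bar a_j-T^p_{ik}\nabla_p\bar a_j$ to get the formula in (b). Finally, $D(\ii\,\partial\varphi)=0$ for real $\varphi$, and $g^{i\bar j}\partial_i\bar\sigma_j$ is real because $d^*d^*\omega=0$.
\end{proof}

We use the following known extension criterion.

\begin{theorem}[{\cite{S1,JS,GJS}, see also \cite[Section 6]{GGS}}]\label{ext}
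If a pluriclosed flow on a finite interval $[0,t_*)$ satisfies $g_t\geq C^{-1}g_0$, then it extends smoothly past $t_*$.
\end{theorem}
Indeed, the associated generalized Hermitian metric $\mathbf G_t$ has constant determinant. The Schwarz lemma of \cite{GJS} gives $\Box\tr_{\mathbf G}\mathbf G_0\le C(\tr_gg_0)\tr_{\mathbf G}\mathbf G_0$, so $\mathbf G_t$ stays uniformly equivalent to $\mathbf G_0$. The Calabi-type estimate of \cite{JS,GJS} then bounds all derivatives.

\subsection{Generalized Einstein--Hilbert functional}
We encode a weight $f$ by the volume form $\nu=e^{-2f}dV_g$, and set
\[
v=\log\det g-2f,\qquad\vartheta=\sigma-\tfrac12\partial v=\tau+\partial f,\qquad d\mu=e^{-f}dV_g,\qquad\cR=-\Delta v-|\vartheta|^2.
\]
The function $v$ is the logarithm of the local density of $\nu$. The other objects are global, as is the Ricci form $\Ric(\nu)=-\frac12dd^cv$. For pluriclosed metrics one has \cite[Section 2.4]{S3}
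\[
2\cR=R-\tfrac1{12}|H|^2+2\Delta_gf-|df|^2,
\]
where $\Delta_g$ is the Riemannian Laplacian. Since $\lambda$ is the lowest eigenvalue of $-4\Delta_g+R-\frac1{12}|H|^2$, the function $\cR$ is constant exactly when $f$ is the minimizer up to a constant, and then $2\cR=\lambda(g)$. Integration by parts in a chart gives
\begin{equation}\label{ibp}
\int_M\tr_g(Da)\,d\mu=2\re\int_M\langle a,\vartheta\rangle\,d\mu.
\end{equation}
We also recall that $\lambda$ is nondecreasing along pluriclosed flow, and is constant only on solitons \cite{OSW,ST2}.

\subsection{Pluriclosed steady solitons}
Let $K$ be a real holomorphic Killing field of a pluriclosed metric $g$. Write $K=\ii(\bar Y-Y)$ with $Y$ holomorphic, and let $y$ be the dual of $Y$. Then $L_Yg=L_{\bar Y}g$ and $K^\flat=\ii(y-\bar y)$. If $K$ preserves $\nu$, then
\[
m_\nu(K):=\partial_kY^k+Yv
\]
is a globally defined real function. Put $P=L_Yg-Dy$. From \eqref{Lie} and $H_{ik\bar p}=-T_{ik\bar p}$ we find
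\begin{equation}\label{real}
dK^\flat+\iota_KH=2\ii\,P_{i\bar p}\,dz^i\wedge d\bar z^p.
\end{equation}
Here the $(2,0)$-parts of the two terms on the left are $\pm\ii\,T_{ik\bar j}\bar Y^j$ and cancel.

\begin{defn}
Such a triple $(g,K,\nu)$ is \emph{admissible} if $\partial\db v=P$, or equivalently if $dK^\flat+\iota_KH+2\Ric(\nu)=0$.
\end{defn}

\begin{lemma}\label{adm}
Let $(g,K,\nu)$ be admissible.
\begin{enumerate}
\item The function $c=2m_\nu(K)+|K|^2$ is constant, and $2\cR=c-2|\vartheta-y|^2$.
\item Every rational curve $C\subset M$ has $c_1(M)\cdot C=0$.
\item If $g$ evolves by pluriclosed flow and $\nu$ by $\partial_tv=\Delta v$, the triple stays admissible with the same constant $c$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $|K|^2=2y_iY^i$. By \eqref{Lie}, $\frac12\partial_{\bar p}c=Y^i(v_{i\bar p}+\partial_{\bar p}y_i)=-T_{ik\bar p}Y^iY^k=0$, so $c$ is constant. Next, $\tr_gL_Yg=\partial_kY^k+\Gamma^i_{ki}Y^k$ is real and $\tr_gDy=2\re(\partial_kY^k+\Gamma^i_{ik}Y^k)$. Therefore
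\begin{equation}\label{trP}
\tr_gP=-\re\partial_kY^k-2\re\sigma(Y).
\end{equation}
This gives $\cR=m_\nu(K)+2\re\vartheta(Y)-|\vartheta|^2$, which proves (a).

Move $C$ by the flow of $\re Y$. Since $L_{\re Y}g=Dy+\partial\db v$, its area is an affine function of time with slope $-2\pi c_1\cdot C$. The area is positive at all real times, which proves (b).

The field $K$ remains Killing along the flow. We have $\partial_tT_{ik\bar p}=\partial_{\bar p}(\partial_i\sigma_k-\partial_k\sigma_i)$, so \eqref{Lie} gives $\partial_tP_{i\bar p}=\partial_{\bar p}\gamma_i$ with
\[
\gamma_i=-\partial_ty_i-(\partial_i\sigma_k-\partial_k\sigma_i)Y^k=(L_{Y-\bar Y}\sigma)_i-2\partial_i\re\sigma(Y).
\]
Since $K$ preserves $\tau$ and $dV_g$, we have $L_{Y-\bar Y}\sigma=-\partial\re\partial_kY^k$. Thus $\gamma=\partial\tr_gP$ by \eqref{trP}. It follows that $v_t=v+\int_0^t\tr_gP$ satisfies $\partial\db v_t=P_t$, and so it is the solution of $\partial_tv=\Delta v$. Finally $\partial_tm_\nu(K)=\gamma(Y)=-\partial_t|Y|^2$, so $c$ does not change.
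\end{proof}

Now let $(g,f)$ be a compact pluriclosed steady soliton. By \cite[Proposition 4.1]{SU},
\begin{equation}\label{V}
L_VJ=0,\qquad L_{JV}g=0,\qquad L_V\omega=\rho_B^{1,1}.
\end{equation}
For $K=2JV$ we have $Y=-2V^{1,0}$ and $y=\vartheta$. Hence $\partial\db v=D\sigma-D\vartheta=-L_Vg-Dy=P$. In other words,
\begin{equation}\label{soladm}
(g,\,2JV,\,e^{-2f}dV_g)\ \text{ is admissible, with }\ c=\lambda(g).
\end{equation}
Taking $a=\partial\varphi$ in \eqref{ibp} shows that $\int_M(\Delta+V)\varphi\,d\mu=0$ for all functions $\varphi$.

The trace of \eqref{sol} determines $f$ up to a constant, so holomorphic Killing fields preserve $f$ and $V$. Let $\fn$ be the space of Bismut-parallel real holomorphic vector fields. It is $J$-invariant. Each $W\in\fn$ is Killing, has constant length, and satisfies
\begin{equation}\label{W}
dW^\flat=\iota_WH,\qquad m_\nu(W)=0.
\end{equation}
The second identity holds because both $W$ and $JW$ preserve $\nu$. If $\rho_B=0$, then $V$ is Bismut-parallel \cite[Section 2.4]{L1}, so $V,JV\in\fn$.

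\begin{lemma}\label{triv}
The fields in $\fn$ act trivially on $H^q(M,T^{1,0}M)$ for all $q$, and on $H^{1,1}_A(M)$.
\end{lemma}
\begin{proof}
Let $W\in\fn$ and $Z=W^{1,0}$. On each of these spaces $L_W$ and $L_{JW}$ are skew-Hermitian for the inner product of harmonic representatives. So $L_Z^*=-L_{\bar Z}$, and it suffices to prove $L_ZL_{\bar Z}=0$. The operator $L_{\bar Z}=\db\iota_{\bar Z}+\iota_{\bar Z}\db$ vanishes on Dolbeault cohomology. For Aeppli cohomology, note that $\iota_Z$ anticommutes with $\db$ and $\iota_{\bar Z}$ with $\partial$. Hence $L_ZL_{\bar Z}\chi\equiv-\iota_Z\iota_{\bar Z}\partial\db\chi$ modulo the images of $\partial$ and $\db$.
\end{proof}

The case $q=0$ shows that $\fn$ and $JV$ generate an abelian group of holomorphic isometries. Its closure is the torus $\bT$ of the introduction. The next lemma is a weighted vanishing theorem of the type studied in \cite{AI}. The completed square in its proof also occurs in \cite{S3}.

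\begin{lemma}\label{h01}
We have $\dim_{\mathbb R}H^{0,1}_{\db}(M)^{\bT}\le\dim_{\mathbb R}\fn$.
\end{lemma}
\begin{proof}
Represent an invariant class by an invariant form $\bar\eta$, so that $\partial\eta=0$. Then $L_V\eta=-L_Y\eta=-\partial(\eta(Y))$. Adding $\partial\varphi$ to $\eta$, with $\varphi$ invariant, changes the function $g^{i\bar j}\partial_{\bar j}\eta_i-\eta(Y)$ by $(\Delta+V)\varphi$. We may therefore assume that this function is constant. Differentiating it and using $\partial\eta=0$ gives
\[
\Delta\eta_k+g^{i\bar j}T^p_{ik}\partial_{\bar j}\eta_p+(L_V\eta)_k=0.
\]
Apply the first identity in \eqref{B} to the flow $\phi_{-t}^*g$ and the forms $\phi_{-t}^*\eta$. We get
\[
(\Delta+V)|\eta|^2=|\nabla\eta|^2+\sum_{i,p}\big|\partial_{\bar i}\eta_p-\overline{T^p_{ik}}\,\eta_k\big|^2.
\]
Both terms vanish, by integration against $d\mu$. Since $\partial\eta=0$, we have $\nabla^B_k\eta_i=\nabla_i\eta_k$. So \eqref{Bis} shows that $\nabla^B\eta=0$, and $(\eta+\bar\eta)^\sharp\in\fn$. Thus a subspace of $\fn$ maps onto $H^{0,1}_{\db}(M)^{\bT}$.
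\end{proof}

\section{The global stability of Bismut--Hermitian--Einstein manifolds and solitons}

\subsection{Holomorphic discs}
In this subsection and the next, we assume that $c_1(M)\cdot C\le0$ for all rational curves $C$. Let $g_t$ be a pluriclosed flow on $[0,t_*)$ with $t_*<\infty$, and let $h=g_0$. Areas of rational curves are nondecreasing in $t$. At $t=0$ they are bounded below, by Lelong's monotonicity. So we can fix $\epsilon_0>0$ such that they all exceed $2\pi\epsilon_0$.

A \emph{disc} is a holomorphic map $u:\bD\to M$ of finite area. We write
\[
A_t(u)=\frac1\pi\int_{\bD}|u'|^2_{g_t},\qquad u_r(z)=u(rz).
\]
The symbol $\fint_r$ denotes the mean over $|z|=r$, and $\fint=\fint_1$.

\begin{lemma}\label{cpt}
For $t_1<t_*$ there is $C$ such that $|u'(0)|_h^2\le CA_t(u)$ whenever $t\le t_1$ and $A_t(u)\le\epsilon_0$. These discs form a normal family.
\end{lemma}
\begin{proof}
If $|u'(0)|$ were unbounded, Brody's reparametrization would give a nonconstant entire curve of $g_t$-area at most $2\pi\epsilon_0$, for some $t\le t_1$. By Bishop's extension theorem it would extend to $\mathbb P^1$, contrary to the choice of $\epsilon_0$. Applying this bound to subdiscs gives $|u'(z)|_h\le C/(1-|z|)$. So a disc of fixed radius is mapped into a coordinate ball, and the mean value inequality finishes the proof.
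\end{proof}

Fix $t$. We call a disc \emph{regular} if $A_t(u)\le\epsilon_0$ and $A_t(u)-A_t(u_r)=O(1-r)$. Let $H^2$ denote the Hardy space.

\begin{lemma}\label{frame}
A regular disc $u$ is continuous on $\overline{\bD}$. There is a holomorphic frame $X_1,\dots,X_n$ of $u^*T^{1,0}M$, continuous on $\overline{\bD}$ and $g_t$-unitary on $\partial\bD$, with the following properties.
\begin{enumerate}
\item If $u'(0)=\sum\xi_jX_j(0)$, then $\displaystyle\sum|\xi_j|^2\le\lim_{r\to1}\frac{A_t(u)-A_t(u_r)}{1-r^2}$.
\item For each $m\geq1$ and each $j$ there is a holomorphic family of discs $U^j(\cdot,\zeta)$, continuous on $\overline\bD$, with $U^j=u$ and $\partial_\zeta U^j=z^mX_j$ at $\zeta=0$. Their areas are smooth in $\zeta$. With the notation $\cL_mF=\sum_j\partial_\zeta\partial_{\bar\zeta}F(U^j)|_{\zeta=0}$ for a functional $F$,
\begin{equation}\label{heat}
\cL_mA_t=\partial_tA_t(u)+mn.
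\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
Lemma \ref{cpt}, applied on the disc of radius $1-|z|$ about $z$, gives $|u'(z)|\le C(1-|z|)^{-1/2}$. So $u$ is continuous on $\overline\bD$. By \cite[Theorem 1.2]{F}, the graph of such a map has a neighborhood in $\mathbb C\times M$ which is fiberwise biholomorphic to an open set in a holomorphic vector bundle over a neighborhood of $\overline\bD$. The bundle is trivial. Thus $u(z)=\Phi(z,w(z))$, where $\Phi$ is holomorphic near the graph of $w:\overline\bD\to\mathbb C^n$ and $\Phi_w$ is invertible. Regularity gives $\int_{r<|z|<1}|w'|^2=O(1-r)$. As $\fint_r|w'|^2$ increases with $r$, we get $w'\in H^2$.

The Gram matrix $E$ of the columns of $\Phi_w$ therefore lies in $W^{1,2}(\partial\bD)$. We recall its Wiener--Masani factorization. Let $\Pi$ be the projection onto $H^2$. The Toeplitz operator $\Pi E$ is positive definite, so $\Pi(E\Xi)=I$ for some matrix $\Xi\in H^2$. The Hermitian matrix $\Xi^*E\Xi$ has no positive Fourier modes, so it is a constant, necessarily positive definite. In particular $\Xi$ is bounded. Taking difference quotients in $\Pi(E\Xi)=I$ now shows that $\Xi'\in H^2$. On $\partial\bD$, the holomorphic function $\det\Xi$ and the antiholomorphic function $\det(E\Xi)$ have the same winding number. Hence $\det\Xi$ has no zeros. Multiplying by a constant matrix, we arrange $\Xi^*E\Xi=I$. Put
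\[
X_j=\Phi_w\Xi e_j,\qquad U^j(z,\zeta)=\Phi\big(z,w(z)+\zeta z^m\Xi(z)e_j\big).
\]
The components of $u'$ in this frame lie in $H^2$, so $\sum|\xi_j|^2\le\fint|u'|^2_{g_t}$. This is (a). The areas are smooth in $\zeta$ because $w',\Xi'\in H^2$.

For any holomorphic map $U(z,\zeta)$ and any pluriclosed metric, the equation $\partial\db U^*\omega=0$ reads
\[
\partial_\zeta\partial_{\bar\zeta}|U_z|^2=\re\partial_{\bar z}\big(\partial_z|U_\zeta|^2+2\langle T(U_\zeta,U_z),U_\zeta\rangle\big).
\]
By Stokes' theorem,
\begin{equation}\label{Levi}
\partial_\zeta\partial_{\bar\zeta}\,\frac1\pi\int_{|z|<r}|U_z|^2=\re\fint_rz\big(\partial_z|U_\zeta|^2+2\langle T(U_\zeta,U_z),U_\zeta\rangle\big).
\end{equation}
For our families we may let $r\to1$, again because $w',\Xi'\in H^2$. Let $\ell=\log\det\langle X_i,X_j\rangle$. The frame is unitary on $\partial\bD$, so there $z\sum\partial_z|z^mX_j|^2=z\ell_z+mn$ and $\sum\langle T(X_j,u'),X_j\rangle=\tau(u')$. Hence
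\[
\cL_mA_t=mn+\re\fint z\big(\ell_z+2\tau(u')\big).
\]
On the other hand, \eqref{PCF} gives $\partial_t|u'|^2=\re\partial_{\bar z}(\ell_z+2\tau(u'))$. So the last term is $\partial_tA_t(u)$.
\end{proof}

\subsection{Long-time existence}
We first show that discs of small area are small, uniformly up to $t_*$. Choose $t_0\in[0,t_*)$ with $4n(t_*-t_0)\le\epsilon_0/2$, and put $\kappa=1/(8n)$.

\begin{lemma}\label{Hol}
There is $C$ such that $(1-|z|^2)^2|u'(z)|_h^2\le CA_t(u)^\kappa$ whenever $t_0\le t<t_*$ and $A_t(u)\le\epsilon_0/4$.
\end{lemma}
\begin{proof}
By M\"obius invariance we may take $z=0$. Let $\epsilon(t)=\epsilon_0-4n(t-t_0)$ and
\[
\chi(A,t)=\kappa\log A-\log(\epsilon(t)-A),\qquad\cW(u,t)=\log|u'(0)|_h^2-\chi(A_t(u),t).
\]
Fix $t_1\in(t_0,t_*)$, and consider pairs with $t_0\le t\le t_1$, $u'(0)\neq0$ and $A_t(u)<\epsilon(t)$. By Lemma \ref{cpt}, $e^{\cW}\le CA^{1-\kappa}(\epsilon-A)$. So along a maximizing sequence $A$ stays away from $0$ and $\epsilon$. Normality and lower semicontinuity of area show that the maximum is attained, say at $(u,t)$. We claim that $t=t_0$. This bounds $\cW$ independently of $t_1$ and proves the lemma.

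Suppose $t>t_0$. Write $A=A_t(u)$, $\dot A=\partial_tA_t(u)$ and $x=A/(\epsilon-A)$. The derivatives of $\chi$ in $A$ are $\chi'=(\kappa+x)/A$ and $\chi''=(x^2-\kappa)/A^2$. The inequality $\partial_t\cW\geq0$ says
\begin{equation}\label{time}
(\kappa+x)\dot A+4nx\le0.
\end{equation}
Comparison with $u_r$ gives $\chi(A,t)-\chi(A_t(u_r),t)\le-\log r^2$. So $u$ is regular, and $\sum|\xi_j|^2\le1/\chi'$ by Lemma \ref{frame}(a).

The variations with $m=2$ fix $u(0)$ and $u'(0)$, so the area has a local minimum along them. Thus $\dot A\geq-2n$ by \eqref{heat}. Now \eqref{time} gives $x\le\kappa$, and in particular $\chi''<0$.

The variations with $m=1$ fix $u(0)$ and replace $u'(0)$ by $u'(0)+\zeta X_j(0)$. Let $A_j$ be the $\zeta$-derivative of the area. The first order condition is $\chi'A_j=\langle X_j(0),u'(0)\rangle_h/|u'(0)|_h^2$. Hence $\chi'\sum\xi_jA_j=1$, and $\sum|A_j|^2\geq1/\chi'$ by Cauchy--Schwarz. The function $\log|u'(0)+\zeta X_j(0)|_h^2$ is subharmonic in $\zeta$, and $\dot A\le0$ by \eqref{time}. So the second order condition gives
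\[
0\le\chi'(\dot A+n)+\chi''\sum|A_j|^2\le n\chi'+\chi''/\chi'.
\]
Therefore $\kappa\le n(\kappa+x)^2+x^2\le(4n+1)\kappa^2$, which is false.
\end{proof}

\begin{proposition}\label{immortal}
If $c_1(M)\cdot C\le0$ for every rational curve $C$, then every pluriclosed flow on $M$ exists for all $t\geq0$.
\end{proposition}
\begin{proof}
Let $\psi=\tr_gh$. By Theorem \ref{ext} it suffices to bound $\psi$ on $[0,t_*)$. The Chern--Lu formula, \eqref{PCF} and $Q\geq0$ give $\Box\psi\le C_0\psi^2$, with $C_0\geq0$ depending only on $h$. Suppose $\psi$ is unbounded. Choose $t_1>t_0$ such that $N=\max_{M\times[0,t_1]}\psi$ is attained at time $t_1$. We will let $N\to\infty$, and $o(1)$ refers to this limit. Put $\Lambda=4(C_0+n)$ and
\[
B(u)=\frac1\pi\int_\bD(1-|z|^2)|u'|_h^2,\qquad\cW(u,t)=\frac1N\fint\psi(u,t)+\Lambda B(u)-NA_t(u),
\]
on the set of pairs with $t_0\le t\le t_1$ and $A_t(u)\le1/N$. The boundary mean is defined as a limit. Indeed, for $\frac12\le r<r'<1$ and a constant depending on $t_1$,
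\begin{equation}\label{mean}
\Big|\fint_{r'}\psi(u,t)-\fint_r\psi(u,t)\Big|\le C\sqrt{(1-r)\big(A_t(u)-A_t(u_r)\big)}.
\end{equation}
The first two terms of $\cW$ are thus continuous on this set under locally uniform convergence. So $\cW$ attains its maximum at some $(u,t)$. Testing with constant discs shows that $\cW(u,t)\geq1$.

Since $h\le Ng_t$, we have $\frac1\pi\int|u'|_h^2\le NA_t(u)\le1$. Consider the Green potential
\[
\mathcal G(z)=\frac2\pi\int_\bD\log\Big|\frac{1-\bar zz'}{z-z'}\Big|\,|u'(z')|_h^2,\qquad\mathcal G_{z\bar z}=-|u'|_h^2.
\]
For fixed $r<1$, the region $|z'|<r$ contributes $o(1)$ to $\mathcal G(0)$ by Lemma \ref{Hol}, and the rest contributes at most $2\log(1/r)$. By M\"obius invariance, $\sup\mathcal G=o(1)$. In particular $B(u)\le\mathcal G(0)=o(1)$. Then $\cW\geq1$ implies
\[
\fint\psi(u,t)=N(1-o(1)),\qquad NA_t(u)=o(1),\qquad\int_\bD|u'|_h^2=o(1).
\]
So for large $N$ we have $t>t_0$, and the area constraint is inactive. Moreover $B(u)-B(u_r)=O(1-r)$. Together with \eqref{mean} and $\cW(u_r,t)\le\cW(u,t)$, this shows that $u$ is regular.

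We use Lemma \ref{frame} with $m=1$. Let $q=\sum|X_j|_h^2$, so that $q=\psi\le N$ on $\partial\bD$. The frame is holomorphic, so $(\log q)_{z\bar z}\geq-C|u'|_h^2$ with $C=C(h)$. Hence $\log q-C\mathcal G$ is subharmonic, and $q\le N(1+o(1))$ on $\bD$. Apply \eqref{Levi} to the pluriclosed metric $h$ and integrate against $2r\,dr$. This gives
\[
\cL_1B\geq\fint q-\frac1\pi\int_\bD|z|^2q-C(h)\int_\bD q\,|u'|_h\geq N\big(\tfrac12-o(1)\big).
\]
Also $\cL_1\fint\psi=\fint\Delta\psi$, since the frame is unitary on the boundary. At the maximum, \eqref{heat} now gives
\[
0\le(\partial_t-\cL_1)\cW=\frac1N\fint\Box\psi-\Lambda\cL_1B+nN\le N\big(C_0+n-\tfrac12\Lambda+o(1)\big).
\]
The right side is negative for large $N$, a contradiction.
\end{proof}

\subsection{Variation in an Aeppli class}
By Lemma \ref{adm}(b), Proposition \ref{immortal} applies to every manifold with an admissible triple. On such a manifold we can flow whole families of metrics for all time, and the flows depend smoothly on the parameter.

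\begin{lemma}\label{contr}
Let $g_{s,t}$ be a smooth family of pluriclosed flows with $\partial_sg=Da$ at $t=0$. Extend $a$ by solving $\partial_ta=\cP a$. Then $\partial_sg=Da$ for all $t$, and $\sup_M|a|_g$ is nonincreasing in $t$.
\end{lemma}
\begin{proof}
The operators $D\sigma$ and $-S+Q$ agree on pluriclosed metrics, so their linearizations agree on pluriclosed tensors. By Lemma \ref{Boch}(b), $Da$ and $\partial_sg$ then solve the same linear parabolic system with the same initial value. The second claim follows from $\Box|a|^2=-|\cD a|^2$.
\end{proof}

We now prove the Harnack inequality. The case $a=0$, $\partial_sv=0$ is the monotonicity of \cite{S2}.

\begin{lemma}\label{Har}
In the setting of Lemma \ref{contr}, let $\nu_{s,t}$ be a smooth family of volume forms with $\partial_tv=\Delta v$. Let $w=\partial_sv+2\re\langle a,\vartheta\rangle$ and $\mathcal M(s,t)=\int_Md\mu$. Then
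\[
\Box\big(\cR-w-|a|^2\big)\geq0,\qquad\partial_t\mathcal M=-\int_M\cR\,d\mu,\qquad\partial_s\mathcal M=\frac12\int_Mw\,d\mu.
\]
\end{lemma}
\begin{proof}
Since $\nabla_iv_{k\bar j}=\nabla_kv_{i\bar j}-T^p_{ik}v_{p\bar j}$, we have $(\cP\partial v)_k=\partial_k\Delta v-2T^p_{ik}v_{p\bar i}$. Recall that $\partial_t\sigma=\cP\sigma$. So $e=\vartheta+a$ satisfies $(\partial_te-\cP e)_k=-T^p_{ik}v_{p\bar i}$, and \eqref{B} gives
\[
\Box|e|^2=-|\nabla e|^2-|\bar\nabla e+T\bar e|^2-2\re\langle T\bar e,\partial\db v\rangle.
\]
We have $(\partial_t+\partial_s)g=De+\partial\db v$. Differentiating $\Box v=0$ therefore gives
\[
\Box(\partial_t+\partial_s)v=-2\re\langle\bar\nabla e,\partial\db v\rangle-|\partial\db v|^2.
\]
As $\cR-w-|a|^2=-(\partial_t+\partial_s)v-|e|^2$, we conclude that
\[
\Box\big(\cR-w-|a|^2\big)=|\nabla e|^2+|\bar\nabla e+T\bar e+\partial\db v|^2.
\]
The local density of $d\mu$ is $\exp\frac12(v+\log\det g)$. So the formulas for $\mathcal M$ follow from \eqref{ibp}, using $\partial_tg=D\vartheta+\partial\db v$ and $\partial_sg=Da$.
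\end{proof}

\begin{proposition}\label{bound}
Let $(g,K,\nu)$ be admissible with constant $c$. Then $\lambda(g')\le c$ for every pluriclosed metric $g'$ in the Aeppli class of $g$.
\end{proposition}
\begin{proof}
Let $g_{s,t}$ be the flow starting at $(1-s)g'+sg$, for $0\le s\le1$. Let $f'$ be the minimizer for $\lambda(g')$, and let $\nu_{s,t}$ solve $\partial_tv=\Delta v$ with initial value $(1-s)e^{-2f'}dV_{g'}+s\nu$.

At $s=0$ we have $2\cR=\lambda(g')$ initially, and $\Box\cR\geq0$. So $2\cR\geq\lambda(g')$ for all $t$. At $s=1$ we have $2\cR\le c$ for all $t$, by Lemma \ref{adm}. Hence
\[
\mathcal M(0,t)\le\mathcal M(0,0)e^{-\lambda(g')t/2},\qquad\mathcal M(1,t)\geq\mathcal M(1,0)e^{-ct/2}.
\]
By Lemma \ref{Har} and the maximum principle, $\cR-w\geq-C$ for all $s$ and $t$. Thus $(\partial_t+2\partial_s)\mathcal M\le C\mathcal M$, which integrates to $\mathcal M(1,t+\frac12)\le e^{C/2}\mathcal M(0,t)$. Letting $t\to\infty$ gives $\lambda(g')\le c$.
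\end{proof}

\subsection{Variation of the complex structure}
Fix a compact soliton $(M,\hat J,\hat g,\hat f)$, with its space $\fn$ and torus $\bT$. Let $\hat K=2\hat JV$ and $\hat\nu=e^{-2\hat f}dV_{\hat g}$. We now construct admissible triples for other complex structures and other Aeppli classes.

\begin{proposition}\label{triple}
Let $J$ be a $\bT$-invariant complex structure whose canonical bundle is equivariantly isomorphic, as a smooth line bundle, to that of $\hat J$. Suppose that $\dim_{\mathbb R}H^{0,1}_{\db}(M,J)^{\bT}\le\dim_{\mathbb R}\fn$. Let $g$ be a $\bT$-invariant pluriclosed metric on $(M,J)$ with $[H]=[\hat H]$. Then there are $W\in\fn$ and an invariant volume form $\nu$ such that $(g,\hat K+W,\nu)$ is admissible, with
\[
c=\lambda(\hat g)-|W|^2_{\hat g}.
\]
\end{proposition}
\begin{proof}
Write $H=\hat H+db$ with $b$ invariant, and start with any invariant volume form $\nu$. It is a Hermitian metric on the anticanonical bundle of $J$. For $K$ in the Lie algebra of $\bT$, its Chern connection satisfies $\nabla_K-L_K=-\ii\,m_\nu(K)$. The same holds for $\hat\nu$ and $\hat J$, and we mark the corresponding objects by hats. Identify the two line bundles by an equivariant isometry. The connections then differ by $-\ii\,\alpha$, for an invariant real $1$-form $\alpha$, and
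\[
\Ric(\nu)=\widehat{\Ric}+d\alpha,\qquad m_\nu(K)=\hat m(K)+\alpha(K).
\]
Replacing $\nu$ by $e^\psi\nu$ replaces $\alpha$ by $\alpha-\frac12d^c\psi$, where $d^c$ refers to $J$.

For $W\in\fn$ put $K=\hat K+W$ and
\[
\eta_W=g(K,\cdot)+\hat g(W-\hat K,\cdot)-\iota_Kb+2\alpha.
\]
By \eqref{soladm}, \eqref{W} and $L_Kb=0$,
\begin{equation}\label{deta}
d\eta_W=dK^\flat+\iota_KH+2\Ric(\nu).
\end{equation}
The right side has type $(1,1)$ for $J$, by \eqref{real}. So $W\mapsto[\eta_W^{0,1}]$ is a real affine map $\fn\to H^{0,1}_{\db}(M,J)^{\bT}$.

Its linear part is injective. Indeed, if $W$ is in the kernel, then
\[
g(W,\cdot)+\hat g(W,\cdot)-\iota_Wb=d\varphi+d^c\psi
\]
for real functions $\varphi,\psi$, which we may take invariant. Evaluating on $W$ at a critical point of $\psi$ gives $|W|_g^2+|W|_{\hat g}^2=0$ there. Since $|W|_{\hat g}$ is constant, $W=0$.

By the dimension hypothesis, the affine map is onto. So $\eta_W=d\varphi+d^c\psi$ for some $W$ and some invariant $\varphi,\psi$. After replacing $\nu$ by $e^\psi\nu$ we have $\eta_W=d\varphi$. Then $(g,K,\nu)$ is admissible by \eqref{deta}. Moreover
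\[
0=\eta_W(K)=|K|_g^2+|W|_{\hat g}^2-|\hat K|_{\hat g}^2+2\alpha(K).
\]
Using $\hat m(W)=0$ and \eqref{soladm}, we obtain
\[
c=2\hat m(\hat K)+2\alpha(K)+|K|_g^2=2\hat m(\hat K)+|\hat K|_{\hat g}^2-|W|_{\hat g}^2=\lambda(\hat g)-|W|_{\hat g}^2.\qedhere
\]
\end{proof}

We can now prove the main results.

\begin{proof}[Proof of Theorem \ref{T2}]
For $J$ near $\hat J$, the projection $T^{1,0}_JM\to T^{1,0}_{\hat J}M$ is an equivariant isomorphism. The space $H^{0,1}_{\db}(M,J)^{\bT}$ is the invariant part of the kernel of an equivariant elliptic operator depending continuously on $J$. So its dimension is upper semicontinuous. By Lemma \ref{h01}, $J$ satisfies the hypotheses of Proposition \ref{triple}.

The average of $g$ over $\bT$ is pluriclosed, with the same class $[H]$ and the same Aeppli class as $g$. By Proposition \ref{triple} it belongs to an admissible triple with $c\le\lambda(\hat g)$. Proposition \ref{bound} gives $\lambda(g)\le\lambda(\hat g)$.

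The hypotheses on $g$ are preserved by pluriclosed flow. So if equality holds, $\lambda$ is constant along the flow from $g$, and $g$ is a soliton.

Finally, suppose that $J=\hat J$ and $\partial(\omega-\hat\omega)=-\db\beta$ for a $(2,0)$-form $\beta$. Let $\xi=\omega-\hat\omega+\beta+\bar\beta$. Then $d\xi$ has type $(3,0)+(0,3)$. For $K$ in the Lie algebra of $\bT$ we get $L_K\omega=(L_K\xi)^{1,1}=(d\iota_K\xi)^{1,1}$, so the Aeppli class of $\omega$ is invariant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Here $\hat K\in\fn$, so $\fn$ generates a dense subgroup of $\bT$. By Lemma \ref{triv}, $\bT$ acts trivially on $H^1(M,T^{1,0}_{\hat J}M)$ and on $H^{1,1}_A(M,\hat J)$.

We use Kuranishi's theorem \cite{Ku} in the following form. Every complex structure close to $\hat J$ is carried, by a diffeomorphism isotopic to the identity, to one whose Beltrami differential is small and $\db^*$-closed with respect to $\hat g$. Such a differential is determined by its harmonic part, and tends to zero in $C^\infty$ with it. The torus $\bT$ preserves these conditions and fixes the harmonic part, so it fixes the differential. The diffeomorphism changes neither $\lambda$ nor $[H]$. We may therefore assume that $J$ is $\bT$-invariant.

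The space $H^{1,1}_A(M,J)$ is the kernel of a fourth order elliptic operator \cite{Sch}. If we build it from the $J$-Hermitian part of $\hat g$, this operator is equivariant and depends continuously on $J$. At $\hat J$ its kernel contains no nonzero form with zero $\bT$-average. By elliptic estimates the same holds for $J$ near $\hat J$. Thus every Aeppli class on $(M,J)$ is invariant, and Theorem \ref{T2} applies.
\end{proof}

\subsection{Dynamical stability}
In this last part $J$ is fixed and $\hat g$ is a soliton. All pluriclosed flows exist for all time, by \eqref{soladm}, Lemma \ref{adm}(b) and Proposition \ref{immortal}. The maps $\cS_tg=\phi_t^*g_t$ form a semigroup, which fixes $\hat g$ by \eqref{V}.

A \emph{path of length $\ell$} is a continuous, piecewise smooth family of pluriclosed metrics $g_s$, $0\le s\le\ell$, together with piecewise smooth forms $a_s$ such that $\partial_sg_s=Da_s$ and $|a_s|_{g_s}\le1$. Any two metrics in an Aeppli class are joined by a path. By Lemma \ref{contr}, $\cS_t$ takes a path to a path of the same length, with $a$ evolving by
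\begin{equation}\label{amod}
\partial_ta=\cP a+L_Va.
\end{equation}
Let $\hat\cP$ be the right side of \eqref{amod} for $\hat g$, and let $\fk=\ker\cD$ for $\hat g$. We use the real inner product of $L^2(d\hat\mu)$.

\begin{lemma}\label{gap}
The space $\fk$ is finite-dimensional and $\hat\cP\fk=0$. There is $\gamma>0$ with $(\hat\cP b,b)\le-\gamma\|b\|^2$ for all $b\perp\fk$. If $k\in\fk$ is dual to $Y$, then $Y$ is holomorphic, commutes with $V$, and satisfies $L_{\re Y}\hat g=Dk$.
\end{lemma}
\begin{proof}
Apply \eqref{B} to the flow $\phi_{-t}^*\hat g$ and integrate. This gives $2(\hat\cP b,b)=-\|\cD b\|^2$. The operator $\cD$ differs from the full covariant derivative by a term of order zero. So Rellich's theorem gives the finite dimension and the constant $\gamma$.

If $k\in\fk$, then $Y$ is holomorphic and $L_Y\hat g=Dk$ by \eqref{Lie}. This tensor is Hermitian, so $\im Y$ is Killing, and hence $[V,Y]=0$. It follows that $(L_Vk)_i=(L_V\hat g)_{i\bar j}k_j=(S-Q)_{i\bar j}k_j$. On the other hand, $\nabla k=0$ gives $\Delta k_i=-S_{i\bar j}k_j$, and $\bar\nabla k=-T\bar k$ then gives $(\cP k)_i=(-S+Q)_{i\bar j}k_j$. So $\hat\cP k=0$.
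\end{proof}

\begin{lemma}\label{reg}
There are $\delta>0$ and constants $C_j$, depending only on $\hat g$, with the following property. For every path starting at $\hat g$, all $s\le\delta$ and all $t\geq3$,
\[
\|a_s(t)\|_{C^j}\le C_j,\qquad\|\cS_tg_s-\hat g\|_{C^j}\le C_js.
\]
\end{lemma}
\begin{proof}
Write $g_s(t)=\cS_tg_s$. For $0<r\le1$ define
\[
\|F\|_{r,t}=\sum_{j=0}^1\Big(r^j\sup|\hat\nabla^jF|+r^{j+1/2}[\hat\nabla^jF]_{1/2}\Big),
\]
where $\hat\nabla$ is the Levi-Civita connection of $\hat g$, and the suprema and parabolic H\"older seminorms are taken on $M\times[t-r^2,t]$. This norm increases with $r$. Fix $t_1<\infty$, and let $E(s)$ be the supremum of $\|g_s-\hat g\|_{r,t}$ over $s+2r^2\le t\le t_1$.

The system \eqref{amod} has scalar principal part, and its coefficients involve only one derivative of the metric. Also $|a|_g\le1$. By the interior Schauder estimates, there are $\epsilon_1,C>0$ depending only on $\hat g$ such that $E(s)\le\epsilon_1$ implies
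\[
\|\partial_sg_s\|_{r,t}=\|Da_s\|_{r,t}\le C/r\qquad\text{for }s+2r^2\le t\le t_1.
\]
Suppose that $E\le\epsilon_1$ on $[0,s)$ with $s\le1$, and let $t\geq s+2r^2$. For $s'<s$ we use this estimate with the radius $\min(1,\sqrt{(t-s')/2})$, which is at least $\max(r,\sqrt{(s-s')/2})$. Integrating in $s'$ gives $E(s)\le3C\sqrt s$.

We have $E(0)=0$. Also $E(s_2)\le E(s_1)+C'(s_2-s_1)$ for $s_1<s_2$, with $C'$ depending on the path and on $t_1$. Choose $\delta\le1$ with $3C\sqrt\delta\le\epsilon_1/2$. A continuity argument gives $E\le\epsilon_1$ for $s\le\delta$, for every $t_1$. Parabolic regularity for \eqref{PCF} and \eqref{amod} now bounds all derivatives of $g_s$ and $a_s$ for $t\geq3$. Integrating $\partial_sg=Da$ finishes the proof.
\end{proof}

The flow thus shortens the first part of a path by a definite amount, and does not lengthen the rest.

\begin{proposition}\label{short}
After decreasing $\delta$, there is $t_2\geq3$ with the following property. Let $g$ be joined to $\hat g$ by a path of length $\ell$, and let $s=\min(\ell,\delta)$. Then there is an automorphism $F$, commuting with $\phi_t$, such that $\cS_{t_2}g$ is joined to $F^*\hat g$ by a path of length $\ell-s/2$. It is the time-one map of a holomorphic vector field of size $O(s)$.
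\end{proposition}
\begin{proof}
For $s'\le s$ and $t\geq3$, Lemma \ref{reg} gives $\partial_ta_{s'}=\hat\cP a_{s'}+O(\delta)$. By Lemma \ref{gap}, the component of $a_{s'}$ orthogonal to $\fk$ has $L^2$ norm at most $C(e^{-\gamma t}+\delta)$. Its $C^1$ norm is bounded. So for $t_2$ large and $\delta$ small, its $C^0$ norm at time $t_2$ is at most $1/10$. Integrating in $s'$,
\[
\cS_{t_2}g_s=\hat g+D(k+b),\qquad k\in\fk,\quad|k|\le Cs,\quad|b|\le s/10.
\]
Let $k$ be dual to $Y$, let $F_r$ be the flow of $\re Y$, and put $F=F_1$. By Lemma \ref{gap},
\[
F^*\hat g=\hat g+D\int_0^1F_r^*k\,dr=\hat g+D\big(k+O(s^2)\big).
\]
For small $\delta$, both $F^*\hat g$ and $\cS_{t_2}g_s$ are at least $\hat g/2$, and they differ by $Db'$ with $|b'|_{\hat g}\le s/5$. So the segment between them can be parametrized as a path of length $s/2$. We follow it by the image under $\cS_{t_2}$ of the remaining path, which has length $\ell-s$.
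\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
We iterate Proposition \ref{short}, pulling back by $F^{-1}$ at each step. This gives $\cS_{jt_2}g=G_j^*g^{(j)}$, where $G_{j+1}=F^{(j)}\circ G_j$ and $g^{(j)}$ is joined to $\hat g$ by a path of length $\ell_j$, with
\[
\ell_{j+1}=\ell_j-\tfrac12\min(\ell_j,\delta).
\]
So $\ell_j=O(2^{-j})$, and $G_j$ converges at this rate in the Lie group $\Aut_0(M,J)$ to some $G$ commuting with $\phi_t$. Once $\ell_j\le\delta$, Lemma \ref{reg} shows that $\cS_tg^{(j)}-\hat g=O(\ell_j)$ in every $C^k$ norm, for $t\geq3$. Hence $\cS_tg\to G^*\hat g$ exponentially. If $\rho_B(\hat g)=0$, then $\phi_t$ preserves $\hat g$ by \eqref{V}, and hence also $G^*\hat g$. So $g_t\to G^*\hat g$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
Metrics in the Aeppli class of $\hat g$ satisfy the hypotheses of Theorem \ref{T2}. So pullbacks of $\hat g$ in the class are maximizers, and every maximizer is a soliton. If $g$ is a soliton in the class, then \eqref{V} gives $\cS_tg=\Psi_t^*g$ with $\Psi_t\in\Aut_0(M,J)$. These metrics converge to $G^*\hat g$, so the maps $\Psi_t$ are uniformly bi-Lipschitz. A subsequence converges to some $\Psi\in\Aut_0(M,J)$, and $\Psi^*g=G^*\hat g$.
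\end{proof}

\end{document}
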